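\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}{Conjecture}
\newtheorem{definition}{Definition}
\newtheorem{construction}{Construction}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bs}{\bar\sigma}

\begin{document}
\title{The Bollob\'as--Eldridge--Catlin conjecture for graphs\\ of at least polylogarithmic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two graphs on $n$ vertices pack if they have edge-disjoint copies in $K_n$. We prove that there is a constant $c$ such that, for all large $n$, two graphs with maximum degrees $a,b\geq(\log n)^c$ pack whenever $(a+1)(b+1)\leq n+1$. The bound $n+1$ cannot be raised. This proves the conjecture of Bollob\'as, Eldridge and Catlin, in its exact form, for this range of degrees.
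\end{abstract}

\section{Introduction and Notation}

We write $N(x)$ for the neighborhood of a vertex $x$, $d(x,U)$ for the number of its neighbors in a set $U$, and $e(U)$ for the number of edges inside $U$. A {\em weight} on a set $X$ is a function $g:X\to[0,1]$. We put $g(U)=\sum_{x\in U}g(x)$ and call $\|g\|=g(X)$ the total of $g$. To {\em pad} a weight is to increase its values until the total is as large as required.

Throughout, $G_1$ and $G_2$ are graphs on sets $X$ and $V$ of the same size, with maximum degrees at most $a$ and $b$. The elements of $V$ are called {\em positions}, and those of $X\times V$ are called {\em pairs}. A {\em line} is the set of pairs containing a given vertex of $X$ or a given position. The pairs $(x,v)$ and $(y,w)$ {\em conflict} if $xy\in E(G_1)$ and $vw\in E(G_2)$. A {\em partial packing} is a matching between $X$ and $V$ in which no two pairs conflict.

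\begin{definition}
A {\em packing} is a partial packing that covers $X$ and $V$. We also view it as a bijection $f:X\to V$. If a packing exists, then $G_1$ and $G_2$ {\em pack}.
\end{definition}

Sauer and Spencer \cite{SS} showed that two graphs on $n$ vertices pack if $2ab<n$. Bollob\'as and Eldridge, and independently Catlin, proposed the following sharp condition.

\begin{conjecture}[\cite{BE,Cat}]\label{conj}
If $G_1$ and $G_2$ have $n$ vertices and $(a+1)(b+1)\leq n+1$, then they pack.
\end{conjecture}

The case where $G_1$ is a disjoint union of copies of $K_{a+1}$ is the Hajnal--Szemer\'edi theorem \cite{HS}. The conjecture was proved for $a=2$ in \cite{AB} (see also \cite{AF}), and for $a=3$ and large $n$ in \cite{CSS}. There are further results when one graph is bipartite \cite{Cs}, has small degeneracy \cite{BKN}, or has small codegree \cite{CK}. Very recently Lin and Yang \cite{LY} proved the conjecture for every fixed $a$ and all $n\geq n_0(a)$.

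Less is known when both degrees grow with $n$. Kaul, Kostochka and Yu \cite{KKY} showed that $(a+1)(b+1)\leq0.6n+1$ suffices if $a,b\geq300$. In 2009 Kun \cite{Kun} announced an asymptotic version for large degrees (and, according to \cite{LY}, the conjecture for large $n$), but to our knowledge no proof has appeared. Our main result gives the exact bound, with no assumption on the structure of the graphs.

\begin{theorem}\label{main}
There are constants $c$ and $n_0$ such that the following holds for $n\geq n_0$. If $G_1$ and $G_2$ have $n$ vertices and maximum degrees at most $a$ and $b$, where $a,b\geq(\log n)^c$ are integers with
\begin{equation}\label{bec}
(a+1)(b+1)\leq n+1,
\end{equation}
then $G_1$ and $G_2$ pack.
\end{theorem}

We do not prove the whole of Conjecture \ref{conj}. The smaller of the two degrees can take about $\sqrt n$ values, and Theorem \ref{main} covers all but the first $(\log n)^c$ of them. The following well-known construction shows that (\ref{bec}) cannot be weakened.

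\begin{construction}\label{constr}
Let $a$ be odd and $n=(a+1)(b+1)-2$. Let $G_1$ consist of $K_{a,a}$ and $b-1$ copies of $K_{a+1}$. Let $G_2$ consist of $K_{b-1}$ and $a$ copies of $K_{b+1}$.
\end{construction}

\noindent In a packing, each $K_{a+1}$ takes one position from each component of $G_2$. The positions left for $K_{a,a}$ induce a perfect matching. Each of its edges has to lie within one side of $K_{a,a}$, which is impossible as $a$ is odd.

\subsection{Outline of the proof}

We treat a packing as a perfect matching and follow the scheme that Khan \cite{Khan} used for perfect matchings in $4$-uniform hypergraphs. Far from the extremal example, one sets aside an absorbing matching, finds an almost perfect matching, and absorbs the rest. Close to the extremal example, one deals with the atypical vertices first, so that the sizes of the remaining parts fit exactly, and finishes with the K\"onig--Hall theorem. Khan's covers by complete partite graphs are replaced here by a random greedy process.

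In a graph with degree bound $a$, the {\em sparsity} of a vertex $x$ is
$$\sigma(x)=1-\frac{2e(N(x))}{a^2}\in[1/a,1].$$
We write $\bs$ for its average, and $\bs_1,\bs_2$ for the averages in $G_1,G_2$ (with degree bounds $a,b$). A graph is {\em $\eps$-sparse} if $\sigma(x)\geq\eps$ for every $x$.

\begin{definition}[Extremal Case with parameter $\alpha$]
A graph is {\em $\alpha$-extremal} if $\bs\leq\alpha$. We are in the extremal case if $G_1$ or $G_2$ is $\alpha$-extremal.
\end{definition}

Section \ref{tools} collects probabilistic tools. In Section \ref{aux} we split a graph into near-cliques and a set of atypical vertices, called guests. The non extremal case is settled in Section \ref{nonext}. In Section \ref{ext} we distribute the guests of each graph among the near-cliques of the other, and complete the packing by two rounds of matchings.

Several ingredients are adapted from earlier work. Absorption is due to R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}, and our absorbing move is the exchange used in \cite{SS}. The gain from sparse neighborhoods, the decomposition into near-cliques and the pairing of non-adjacent vertices come from Molloy and Reed \cite{MR,Reed}. The process of Section \ref{greedy} follows the approach to independent transversals in \cite{RS,LS}. Lemma \ref{frac} refines a separation argument of Keevash and Mycroft \cite{KM}. Lemma \ref{color} uses a reserve in the manner of \cite{Mon,NP} and the usual absorbers for cliques; for classes of bounded size it is close to the non-extremal theorem of \cite{GHH}. Matching inside a random sample is familiar from \cite{ACK}, and rounding by flows from \cite{Bar}.

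\section{Main tools}\label{tools}

From now on $n$ is large, every graph has at most $n$ vertices, and $L=\log n$ is the natural logarithm. A {\em parameter} is a number $L^{-c}$ with $c\geq1$ constant. We write $\alpha\ll\beta$ if $\alpha\leq\beta^M$ for a sufficiently large absolute constant $M$. An event holds {\em whp} if it fails with probability $n^{-\omega(1)}$, so polynomially many such events hold together whp. The first fact is a case of Freedman's inequality \cite{Fr}.

\begin{fact}\label{freed}
Let $Y_1,Y_2,\ldots\in[0,\mu]$ be revealed in order, let $y_i$ be the expectation of $Y_i$ given the past, and suppose that $\sum y_i\leq s$ always. Then whp $|\sum_{i\leq j}(Y_i-y_i)|\leq L\sqrt{s\mu}+L^2\mu$ for all $j$. In particular, whp $\sum Y_i\leq2s+2L^2\mu$.
\end{fact}

\begin{fact}\label{track}
Suppose in addition that $\mu\leq L^{-4}$, $s\leq10L$ and $Z_i=(1-Y_i)Z_{i-1}$. Then whp $Z_j=Z_0\exp(-\sum_{i\leq j}y_i\pm L^2\sqrt\mu)$ for all $j$.
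\end{fact}

\noindent This follows from Fact \ref{freed} and $\log(1-Y_i)=-(1\pm\mu)Y_i$. We call $Y_i$ the {\em relative decrement} and $y_i$ the {\em rate} of $Z$. When we use these facts to maintain estimates along a process, we stop the process as soon as one of the estimates fails.

\begin{lemma}\label{ES}
Let $Z$ be a function of a finite family $T$ of independent variables. Let $Z^{(e)}$ be obtained by resampling the variable $e$, and let $W=\sum_e\E[(Z-Z^{(e)})^2\mid T]$. Suppose that $W\leq n^5$ always, and that $\Prob(W>w)\leq e^{-3L^2}$ for some $w\geq1$. Then whp $|Z-\E Z|\leq L\sqrt w$.
\end{lemma}
\begin{proof}
By \cite[Theorem 2]{BBLM}, $\|Z-\E Z\|_q\leq4\sqrt{q\|W\|_{q/2}}$ for all $q\geq2$. For $q=L$ we have $\|W\|_{q/2}\leq2w$. Now apply Markov's inequality to the $q$th moment.
\end{proof}

\begin{lemma}\label{hall}
Consider a bipartite graph with sides of size $m\geq L^2$. Suppose that all degrees on the first side are at least $0.9m$, and all degrees on the second side are at least $m/5$. Mark each edge independently with probability $L^2/m$. Then whp there is a perfect matching of marked edges.
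\end{lemma}
\begin{proof}
Otherwise, by the K\"onig--Hall theorem, there are subsets $S$ and $T$ of the first and second side with $|S|+|T|=m+1$ and no marked edge between them. If $|T|\geq0.15m$, then at least $m|S|/20$ edges join $S$ and $T$. If not, then $|S|\geq0.85m$ and at least $m|T|/20$ edges do. Summing over $j=\min(|S|,|T|)$, the probability of failure is at most $\sum_{j\geq1}2m^{2j}e^{-L^2j/20}$.
\end{proof}

\section{Auxiliary results}\label{aux}

\begin{fact}\label{basic}
Let $G$ have degree bound $a$, and let $1/a\ll\eps$.
\begin{enumerate}
\item[(i)] For every $x$ we have $\sum_{y\in N(x)}\sigma(y)\leq3a\sigma(x)$.
\item[(ii)] If $G$ is $\eps$-sparse, then every set of at least $(1-\eps/10)a$ vertices spans at least $\eps a^2/100$ non-edges.
\end{enumerate}
\end{fact}
\begin{proof}
For (i) put $m_y=a-d(y,N(x))$. Then $\sum_{y\in N(x)}m_y\leq\sigma(x)a^2$ and $e(N(y))\geq e(N(x))-am_y$, so $\sigma(y)\leq\sigma(x)+2m_y/a$. If a set violates (ii), then one of its vertices $x$ has at most $\eps a/40$ non-neighbors in it. This gives $2e(N(x))\geq(1-\eps/7)^2a^2-\eps a^2/50>(1-\eps)a^2$, a contradiction.
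\end{proof}

\begin{lemma}\label{rows}
Let $G$ have $n$ vertices and degree bound $a$, and let $1/a\ll\eps$. There are disjoint sets of vertices, called {\em rows}, with the following properties. The vertices in no row are called {\em guests}.
\begin{enumerate}
\item[(R1)] Each row $R$ has size $a+1-s_R$, where $0\leq s_R\leq\eps^4a$. At most $6as_R$ edges leave $R$, and each vertex of $R$ has at most $\eps a$ neighbors outside $R$.
\item[(R2)] At most $\eps^4a$ guests are designated as {\em extras} of $R$. Each has at least $0.55a$ neighbors in $R$ and is assigned a non-neighbor in $R$, its {\em partner}. The partners are distinct. Every guest that is not an extra of $R$ has at most $2a/3$ neighbors in $R$.
\item[(R3)] A guest that is not an extra of any row has sparsity more than $\eps^6$.
\item[(R4)] The number of guests plus $\sum_Rs_R$ is at most $2\bs n/\eps^6$. The sparsities of the vertices in rows sum to at most $\eps n$.
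\end{enumerate}
\end{lemma}
\begin{proof}
Call $x$ dense if $\sigma(x)\leq\eps^6$. For such $x$ write $\sigma=\sigma(x)$, and let $Q(x)$ be the set of vertices with more than $0.6a$ neighbors in $N(x)$. We have $|N(x)|\geq(1-\sigma)a$ and $\sum_{y\in N(x)}(a-d(y,N(x)))\leq\sigma a^2$. So $N(x)$ spans at most $\sigma a^2/2$ non-edges, and at most $\sigma a^2$ edges leave it. Hence
$$x\in Q(x),\qquad |Q(x)\setminus N(x)|\leq2\sigma a,\qquad|N(x)\setminus Q(x)|\leq3\sigma a.$$
Suppose that $x,x'$ are dense and $Q(x)$ meets $Q(x')$. Then $|N(x)\cap N(x')|>0.2a$. Between $N(x)\cap N(x')$ and $N(x')\setminus N(x)$ there are at most $\eps^6a^2$ edges and at most $\eps^6a^2$ non-edges. So $|N(x')\setminus N(x)|\leq10\eps^6a$, and $x'\in Q(x)$.

Repeatedly select $Q(x)$, where $x$ is a dense vertex of least sparsity outside the sets selected so far. By the above, the selected sets are disjoint. They cover the dense vertices, and $x$ has the least sparsity in $Q(x)$.

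Fix a selected set $Q=Q(x)$. Let $E$ be the number of edges leaving $Q$, and let $\bar d$ be the average degree of the complement of $G[Q]$. Then
$$|Q|-1-a+E/|Q|\leq\bar d\leq7\sigma a,$$
and so $E\leq13\sigma a^2$. The complement has maximum degree at most $0.41a-1$. By Vizing's theorem it has a matching of size $\lceil1.2\bar d\,\rceil$.

Call a vertex of $Q$ bad if it has at least $\eps a/2$ neighbors outside $Q$. There are at most $26\sigma a/\eps$ bad vertices, and each has at least $\eps a/3$ non-neighbors in $Q$. While some bad vertex is unmatched or is matched to a bad vertex, rematch it to an unmatched non-neighbor that is not bad. We end with a matching of size $\mu$, where $1.2\bar d\leq\mu\leq30\sigma a/\eps$. Remove one end of each of its edges from $Q$, choosing the bad end if there is one. The removed vertices are the extras, their mates are the partners, and what remains is the row $R$. We have
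$$\mu/6+E/|Q|\leq s_R=a+1-|Q|+\mu\leq40\sigma a/\eps,$$
and at most $E+\mu a\leq6as_R$ edges leave $R$. Now (R1)--(R3) follow.

At most $\bs n/\eps^6$ vertices are not dense, and the sum of $\sigma(x)|Q(x)|$ over the selected sets is at most $\bs n$. This gives the first part of (R4). By Fact \ref{basic}(i) the sparsities in $Q$ sum to at most $5\eps^6a$, which gives the second part.
\end{proof}

A guest is {\em heavy} for $R$ if it has more than $\eps a$ neighbors in $R$. Thus the extras of $R$ are heavy for $R$. A guest is heavy for at most $1/\eps$ rows, and at most $6s_R/\eps\leq6\eps^3a$ guests are heavy for $R$. For a set $I$ of guests, $\hat I$ denotes $I$ together with the partners of its extras; for one guest we write $\hat x$. In the {\em guest graph} $F$, two guests $x,y$ are adjacent if $G$ has an edge between $\hat x$ and $\hat y$, or if both are heavy for the same row.

\begin{lemma}\label{guest}
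The guest graph has maximum degree at most $a$ and is $\eps^8$-sparse.
\end{lemma}
\begin{proof}
An extra has degree at most $0.45a+\eps a+6\eps^2a$ in $F$. Let $x$ be another guest, heavy for $j$ rows. In each of them it has at least $(\eps-\eps^4)a$ neighbors that are not partners. So its degree in $F$ is at most $a-j(\eps-\eps^4-6\eps^3)a$. Thus all degrees are at most $a$. A guest that is heavy for some row has degree at most $(1-\eps/2)a$, and hence sparsity at least $\eps/2$ in $F$.

Let $x$ be heavy for no row. If at least $\eps^6a/10$ of its neighbors in $F$ are heavy, then their small degrees give $x$ sparsity at least $\eps^7/20$. Otherwise its sparsity in $F$ is at least $\eps^6-\eps^6/5$, by (R3) and because $F$ and $G$ agree on the guests that are not heavy.
\end{proof}

In the next two lemmas $1/d\ll\eps$, and $F$ is any $\eps$-sparse graph with degree bound $d$. We are given at most $n^3$ weights on $V(F)$, each of total at most $2d$. A set $I$ is {\em good} if it is independent and $g(I)\leq3L^2$ for each given weight $g$.

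\begin{lemma}\label{pick}
Let $1\leq j\leq\sqrt d$, and let $U$ be a nonempty set of at least $(j-1-\eps/20)d$ vertices. Then $U$ contains a good $j$-set. If $|U|\geq d/3$, this set can be chosen at random so that it contains each vertex with probability $O((j+|U|/d)/(\eps d))$.
\end{lemma}
\begin{proof}
For $j=1$ take a uniformly random vertex. Otherwise pick $j-2$ vertices in turn, each uniformly among the {\em available} vertices of $U$, meaning those neither equal nor adjacent to an earlier pick. The $i$th pick has at least $(j-i-1)d$ options. At least $(1-\eps/10)d$ vertices remain available. Add a uniformly random non-edge among them, using Fact \ref{basic}(ii). By Fact \ref{freed} the result is good whp, and we condition on this event.
\end{proof}

\begin{lemma}\label{frac}
Let $2\leq k\leq\sqrt d$, $1/n\leq\lambda\leq1$ and $\bar k=k-1+\lambda$. Suppose that $F$ has $N\geq(1-\lambda\eps/(10^3k^2))\bar k(d+1)$ vertices. Then there is a random good set that has size $k$ with probability $\lambda$ and size $k-1$ otherwise, and that contains each vertex with probability $\bar k/N$.
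\end{lemma}
\begin{proof}
Put $D=d+1$ and note that $N>(k-1)D$. If the lemma fails, a linear function separates the constant vector $\bar k/N$ from the attainable vectors of probabilities. Order the vertices by decreasing coefficient and sum by parts. We see that it suffices to find, for each linear order, a random good set $I$ with the required law of $|I|$ and
\begin{equation}\label{prefix}
\E|I\cap S|\geq\bar k|S|/N\quad\mbox{for every initial segment }S.
\end{equation}

Let $h\in\{k-1,k\}$. We pick $h$ vertices in turn, the $j$th uniformly among the first $W_j$ available vertices. For $1\leq t\leq h$, rule $A_t$ has $W_j=(t-j)D$ for $j<t$, $W_t=1$, and $W_j=\max(1,(h-j)D)$ for $j>t$. For $t<h$, rule $B_t$ is the same except that $W_t=\lceil(1-\eps/10)D\rceil$ and $W_{t+1}=1$. We use one of these $2h-1$ rules, chosen uniformly. Each pick makes at most $D$ vertices unavailable. So the rules can be carried out, and all picks lie among the first $(h-1)D+1$ vertices. At most three picks have $W_j=1$, and the other values $1/W_j$ sum to $O(L/D)$. Hence $I$ is good whp by Fact \ref{freed}.

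Fix a nonempty initial segment $S$ and let $s=|S|/D$. If $s>k-1$, then $I\subset S$ and (\ref{prefix}) holds. Let $s\leq k-1$. Let $I_j$ be the set of the first $j$ picks, and let $u_j$ be the number of vertices of $S$ available after them. Under every rule
$$|I_j\cap S|+\min(h-j,\,u_j/D)$$
is a submartingale. Indeed, if $u_{j-1}\geq W_j$, the first term gains $1$ and the second loses at most $1$. If $0<u_{j-1}<W_j$, then $W_j\leq(h-j)D$, so the minimum equals $u/D$ before and after the pick. In this case the first term gains $u_{j-1}/W_j$ in expectation, while each available vertex of $S$ is lost with probability at most $D/W_j$. Thus every rule gives $\E|I\cap S|\geq s$.

Now let $h=k$ and $t=\lceil s\rceil$. If $s\leq t-\eps/10$, then $A_t$ gives $|I\cap S|\geq t\geq s+\eps/10$. Otherwise, under $B_t$, the first $t-1$ picks and all $W_t$ candidates for the next pick lie in $S$. By Fact \ref{basic}(ii), with probability at least $\eps/100$ this pick has a non-neighbor among the candidates, and then pick $t+1$ lies in $S$ too. So $B_t$ gives $\E|I\cap S|\geq s+\eps/100$.

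Choose $h=k$ with probability $\lambda$, and for each $h$ condition on $I$ being good. Then $\E|I\cap S|\geq s+\lambda\eps/(300k)\geq\bar k|S|/N$.
\end{proof}

\section{The Non Extremal Case}\label{nonext}

We prove more than the non extremal case requires, since we use the result again in Section \ref{ext}.

\begin{theorem}\label{nonextThm}
Let $\xi\ll\eps$, $a,b\geq1/\xi$, $|X|=|V|=N\leq n$ and $ab\leq(1+\xi)N$. Suppose that $\bs_1\bs_2\geq\eps$, or that $G_1$ is $\eps$-sparse. Let at most $\xi N$ pairs in each line be {\em forbidden}. Let at most $n^5$ {\em tests} $(g,h)$ be given, where $g$ and $h$ are weights on $X$ and $V$ of total at least $1/\xi$. Then there is a packing $f$ without forbidden pairs such that every test satisfies
$$\sum_{x\in X}g(x)h(f(x))\leq L\|g\|\|h\|/N+L^3.$$
\end{theorem}

Increasing $a$ does not decrease any sparsity, so we assume $N\leq ab\leq(1+3\xi)N$. In particular $a,b\leq2\xi N$. Let
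$$\xi\ll\delta\ll\eta\ll\gamma=\eps^2,\qquad p=1/100,\qquad\rho_0=1-p+\gamma.$$
The {\em tracked} weights are those in the tests and the indicators of neighborhoods, the latter padded to total $a$ in $X$ and $b$ in $V$. Each estimate below that is stated for $X$ is also claimed for $V$, with the same proof.

\subsection{The absorbing matching}

\begin{lemma}[Absorbing Lemma]\label{absorb}
There are a partial packing $M_0$ without forbidden pairs and a weight $\omega_0$ on $X\times V$ such that the following hold. The weight vanishes on forbidden pairs and on pairs that conflict with $M_0$. The uncovered sets $X_0,V_0$ have size $m_0=(1-p\pm\delta^2)N$. For all tracked $g$, all $x\in X$ and all $u\in V$,
\begin{gather}
g(X_0)=e^{\pm\delta^2}\|g\|m_0/N,\qquad\omega_0(\{x\}\times V_0)=e^{\pm\delta^2}\rho_0m_0,\label{start}\\
\sum_{(y,v)\in M_0}\omega_0(x,v)\,\omega_0(y,u)\geq pN/2.\label{swaps}
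\end{gather}
Moreover, $M_0$ contributes at most $\|g\|\|h\|/N+2L^2$ to each test.
\end{lemma}
\begin{proof}
Two distinct pairs {\em clash} if they conflict or share a line. A pair clashes with at most $4N$ others. With $c_0=10^{-6}$ put
$$\lambda(y,w)=1-c_0(\sigma(y)-\bs_1)(\sigma(w)-\bs_2).$$
This function sums to $N$ on every line. {\em Try} each pair independently with probability $2p/N$. {\em Keep} a tried pair $e$ if it clashes with no tried pair and an independent coin of $e$ shows heads. The first condition has probability at least $1-8p$, so we can bias the coins so that $e$ is kept with probability exactly $p\lambda(e)/N$. Let $M_0$ consist of the kept pairs that are not forbidden. Call a pair {\em free} if it conflicts with no pair of $M_0$.

We claim that each pair $(x,v)$ is free with probability at least $\rho_0$. Let $B=N(x)\times N(v)$, $t=|B|/(ab)$ and $s=\max(\sigma(x),\sigma(v))$. Let $Y$ count the kept pairs in $B$. We have $\lambda(y,w)\leq1-c_0\bs_1\bs_2+c_0(\sigma(y)+\sigma(w))$, so Fact \ref{basic}(i) gives
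$$\E Y\leq pt(1-c_0\bs_1\bs_2)+6pc_0s+O(\xi).$$
At least $(t^2-1+s-2\xi)a^2b^2$ ordered couples of distinct pairs in $B$ do not clash. For such a couple, the probability that both are kept and that no other pair of $B$ is tried is at least $(p/2N)^2(1-2p/N)^{ab}$. Hence
$$\Prob(Y\geq2)\geq p^2(t^2-1+s-2\xi)/16.$$
Now $\Prob(Y\geq1)\leq\E Y-\Prob(Y\geq2)$, and either $t\leq1-s/4$ or $t^2-1+s\geq s/2$. In both cases
$$\Prob(Y\geq1)\leq p-pc_0(\bs_1\bs_2+s)+O(\xi)\leq p-\gamma,$$
as claimed. Put $\omega_0(e)=\rho_0/\Prob(e\mbox{ is free})$ if $e$ is free and not forbidden, and $\omega_0(e)=0$ otherwise.

Each vertex and position is covered with probability $p+O(\xi)$. We next show that the events that $(x,v)$ is free and that $v$ is covered are almost independent. To condition on $(z,v)$ being kept, we try it, set its coin to heads, and cancel the tries of all pairs that clash with it. This changes the fate of $e\in B$ only if $e$ was tried and clashes with $(z,v)$, or with a tried pair that clashes with $(z,v)$. A pair outside the line of $v$ clashes with at most $a+1$ pairs of that line. So such a change has probability $O(a/N)=O(\xi)$ on average over $z$. It follows that
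$$\E\,\omega_0(\{x\}\times V_0)=(1+O(\xi))\rho_0(1-p)N.$$

For concentration, let $Z$ be a function of the set $M_0$ that changes by at most $c(y)$ when a pair containing $y$ is added or removed. With probability at least $1-e^{-3L^2}$, each pair equals or clashes with at most $L^2$ tried pairs. Resampling the try and the coin of $e$ has no effect unless $e$ is tried before or after. It affects only $e$ and the tried pairs that clash with $e$. On the above event, the Cauchy--Schwarz inequality therefore bounds $W$ in Lemma \ref{ES} by $2L^6\sum_yc(y)^2$. For $g(X_0)$ we take $c=g$; this includes $m_0$, with $g=1$. For $\omega_0(\{x\}\times V_0)$ we take $c=1+b\mathbf 1_{N(x)}$, so that $\sum c(y)^2=O(\xi N^2)$. In each case the relative error is $O(L^4\sqrt\xi)$ whp, and (\ref{start}) follows.

By (\ref{start}), a vertex has at most $1.1pa$ covered neighbors and a position has at most $1.1pb$. So at most $1.3p^2N+\xi N$ pairs $(y,v)\in M_0$ have $\omega_0(x,v)=0$, and likewise for $\omega_0(y,u)=0$. The nonzero values of $\omega_0$ are at least $\rho_0$, which gives (\ref{swaps}). The bound on the tests is Fact \ref{freed} applied to the tried pairs.
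\end{proof}

\subsection{The almost perfect matching}\label{greedy}

We extend $M_0$ by one pair at a time. After $i$ steps the uncovered sets $X_i,V_i$ have size $m_i=m_0-i$, and we stop when $m_i=\lceil\eta N\rceil$. Put
$$\rho_i=\rho_0-\frac{(1+\gamma/2)i}{N},\qquad\kappa_i=1-\frac{\rho_{i+1}}{\rho_i}=\frac{1+\gamma/2}{N\rho_i},\qquad\delta_i=\delta\Big(\frac{m_0}{m_i}\Big)^5.$$
Then $\rho_i\geq\gamma/3$ and $\delta_i\leq\sqrt\delta$. We maintain a weight $\omega_i$ on all of $X\times V$ such that, for all tracked $g$ and all $x\in X$, $u\in V$,
\begin{gather}
g(X_i)=e^{\pm\delta_i}\|g\|m_i/N,\qquad\omega_i(\{x\}\times V_i)=e^{\pm\delta_i}\rho_im_i,\label{inv}\\
Z_i(x,u):=\sum_{(y,v)\in M_0}\omega_i(x,v)\,\omega_i(y,u)\geq\gamma^4N.\label{invZ}
\end{gather}

Choose the next pair from $X_i\times V_i$ with probability proportional to $\omega_i$. By (\ref{inv}), each uncovered vertex or position is used with probability $e^{\pm2\delta_i}/m_i$. Also, the probability $\pi_i(e)$ that the chosen pair conflicts with a given pair $e$ is at most $e^{3\delta_i}ab/(N^2\rho_i)\leq\kappa_i$. If it does conflict with $e$, put $\omega_{i+1}(e)=0$. Otherwise put
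$$\omega_{i+1}(e)=\omega_i(e)\,\frac{1-\kappa_i}{1-\pi_i(e)}.$$
The weights never increase, and we keep a partial packing without forbidden pairs.

We apply Fact \ref{track}. One step sets at most $b$ values to zero in the line of a vertex, and at most $a$ in the line of a position. So the quantities in (\ref{inv}) and (\ref{invZ}) have relative decrements at most $\sqrt\xi$, and the error term in Fact \ref{track} is at most $\delta^2$.

The rate of $g(X_i)$ is $(1\pm3\delta_i)/m_i$. A pair that covers $v$ does not conflict with $(x,v)$, so the rate of $\omega_i(\{x\}\times V_i)$ is $\kappa_i+(1\pm3\delta_i)/m_i$. Since $\sum_{j<i}3\delta_j/m_j\leq3\delta_i/5$, whp (\ref{inv}) persists. Each term of $Z_i(x,u)$ is multiplied in expectation by at least $(1-\kappa_i)^2(1-\pi-\pi')/((1-\pi)(1-\pi'))$ for some $\pi,\pi'\leq\kappa_i$. So the rate of $Z_i(x,u)$ is at most $3\kappa_i$. Whp $Z_i(x,u)\geq(pN/4)(\rho_i/\rho_0)^3$, and (\ref{invZ}) persists too.

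Step $i$ contributes at most $2\kappa_i\|g\|\|h\|/N$ to a test in expectation, and $\sum\kappa_i\leq\log(3/\gamma)=O(\log L)$. By Fact \ref{freed} the total contribution is whp at most $O(\log L)\|g\|\|h\|/N+2L^2$.

\subsection{Absorbing the rest}

Match the uncovered vertices to the uncovered positions arbitrarily, and treat the resulting pairs $(x,u)$ in turn. By (\ref{invZ}) there are at least $\gamma^4N$ pairs $(y,v)\in M_0$ such that $(x,v)$ and $(y,u)$ have positive final weight. Discard $(y,v)$ if it has already been replaced, if $y\in N(x)$, or if $(x,v)$ or $(y,u)$ conflicts with a {\em new} pair, that is, one created earlier in this stage. Choose one of the others uniformly, and replace it by the new pairs $(x,v)$ and $(y,u)$. The result is again a partial packing.

Suppose that the new pairs cover at most $\sqrt\eta\,a$ neighbors of each vertex and at most $\sqrt\eta\,b$ neighbors of each position. Then we discard at most $2\eta N+a+2\sqrt\eta\,ab\leq\gamma^4N/2$ candidates. So each candidate is chosen with probability at most $2/(\gamma^4N)$. By (\ref{inv}) and Fact \ref{freed}, whp the new pairs cover only $O(\eta\gamma^{-4})a$ neighbors of a vertex, and similarly for positions. Hence the supposition holds to the end, and we obtain a packing. In the same way, the new pairs whp contribute at most $O(\eta\gamma^{-4})\|g\|\|h\|/N+O(L^2)$ to a test. Adding the three contributions proves Theorem \ref{nonextThm}. \qed

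\section{The Extremal Case}\label{ext}

\subsection{Coloring the guests}

\begin{lemma}\label{color}
Let $1/a\ll\theta\ll1/K\ll\eps$. Let $F$ be an $\eps$-sparse graph with degree bound $a$ on $N\geq a/2$ vertices. Let $q\leq(1+\theta)a$ colors have prescribed sizes $k_1,\ldots,k_q\geq0$, with sum $N$ and maximum $k$. Suppose that
\begin{equation}\label{even}
|\{i:k_i=k\}|\leq N-(k-1)a+\theta N,
\end{equation}
and, if $N\leq2a$, that some $k_i\notin\{0,2\}$. Let at most $\theta a$ colors be forbidden for each vertex, with each color forbidden for at most $\theta N$ vertices. Let at most $n^3$ weights be given. Then $F$ has a proper coloring $\phi$ with the prescribed class sizes that avoids the forbidden colors and satisfies:
\begin{enumerate}
\item[(a)] $g(I)\leq2L^3$ for each color class $I$ and each given weight $g$ on $V(F)$ with $\|g\|\leq a$;
\item[(b)] $\sum_xg(x)h(\phi(x))\leq K(\|g\|\|h\|/a+1)$ for each given $g$ and one given weight $h$ on the colors.
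\end{enumerate}
\end{lemma}
\begin{proof}
Take $1/K\ll\xi\ll\eps$. By (\ref{even}) we have $(k-1)a\leq(1+\theta)N$, and clearly $N\leq2ka$.

Suppose that $k\geq\xi^{-2}$. Apply Theorem \ref{nonextThm}, with $b=k$, to $F$ and a disjoint union of cliques of sizes $k_i$. For (a), test $g$ against the indicator of each clique. For (b), test $g$ against the weight that equals $h(i)$ on the $i$th clique. Weights of total less than $1/\xi$ are first padded to that total. This proves the lemma, so from now on $k<\xi^{-2}$. We call a set good if it is good for the weights in (a).

\medskip\noindent{\bf Rare colors.} Put $\gamma=\xi^5$. A positive size is {\em common} if at least $\gamma a$ colors have it, and {\em rare} otherwise. We use the same words for the colors. By (\ref{even}) and $q\leq(1+\theta)a$, at most $3k\theta a$ colors have size at most $k-2$. Also, if $k\geq2$, at least $(1-4\theta)a$ colors have positive size. So some size is common, only $k-1$ and $k$ can be common, and the rare colors need at most $\xi a$ vertices in all.

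Choose the classes of the rare colors in turn by Lemma \ref{pick}. For $U$ take the unused vertices for which the color is allowed. Each class contains a given vertex with probability $O(k/(\eps a))$. By Fact \ref{freed}, whp these classes contribute at most a third of the bound in (b).

Let $F'$ be the graph on the remaining $N'$ vertices, and let $q'$ be the number of common colors. It suffices to partition $F'$ into independent sets of the right sizes that satisfy (a). Indeed, each such set is forbidden at most $k\theta a$ colors, and each color is forbidden for at most $2k\theta a$ sets. For each common size, Lemma \ref{hall} then matches the sets to the colors. Fact \ref{freed}, applied to the marked edges, gives (b).

Let $k'$ and $k''$ be the largest and the smallest common size. If $k'=1$ there is nothing more to do.

\medskip\noindent{\bf Case 1:} $k'=2$.

We need a matching of size $N'-q'\leq N'/2$ in the complement of $F'$, where $q'\geq(1-2\gamma)a$. Suppose that the largest matching has size $\nu<N'-q'$. By the Tutte--Berge formula, deleting some set $Y$ from the complement leaves $j\geq|Y|+N'-2\nu\geq2$ components. Let the smallest have $s$ vertices. Different components are completely joined in $F$, so $(j-1)s\leq N'-|Y|-s\leq a$. Therefore
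$$j\geq2N'-2\nu-a-s\geq(1-4\gamma)a-s.$$
As $F$ contains $K_j$, Fact \ref{basic}(ii) gives $j\leq(1-\eps/10)a$. We obtain in turn $s\geq\eps a/20$, $j\leq1+20/\eps$, $s\geq(1-5\gamma)a$ and $j=2$. So $Y=\emptyset$, the required matching is perfect, and the two components are odd. Each has at most $a$ vertices and induces maximum degree at most $5\gamma a$ in $F$.

If there were no rare color, we would have $N\leq2a$ and all $k_i\in\{0,2\}$. So there is a rare color, and its size is $1$ or $3$. Uncolor its class and match its vertices to non-neighbors in $F'$. Exactly one of the two components now has an odd number of unused vertices. Choose a new allowed class for the rare color inside that component; this adds at most $3$ to the sum in (b). By Dirac's theorem, what remains of each component has a perfect matching.

\medskip\noindent{\bf Case 2:} $k'\geq3$.

Let $\lambda\geq\gamma/2$ be the proportion of common colors that have size $k'$, and let $\zeta=\lambda\eps/(10^4k^2)$. If two sizes are common, then $q'\geq(1-7k\theta)a$. Otherwise $\lambda=1$ and $q'\geq(1-2\gamma)a$. In both cases
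$$q'\geq(1-\zeta)a,\qquad N'=(k'-1+\lambda)q'.$$
Take integers $z,t$ with $1/a\ll1/z\ll1/t\ll\theta$. We use the following observation twice.

Start with a set $W_0$ of at least $a$ vertices and repeatedly delete at most $k$ of them. Suppose that in each step all remaining vertices have the same probability of deletion. Let $W$ be the current set and $d=a|W|/|W_0|$. Then whp, for as long as $d\geq t/2$,
\begin{equation}\label{inherit}
F[W]\mbox{ has degree bound }\lceil(1+\theta)d\rceil\mbox{ and is $(\eps/2)$-sparse, and }g(W)\leq2d
\end{equation}
for the weights in (a). To see this, pad these weights to total $a$ on $W_0$, and extend each set $N(x)\cap W_0$ to an $a$-subset $A_x$ of $W_0$. The quantities $|W|$, $g(W)$ and $|A_x\cap W|$ all have the same rate. Consider also the number of $2$-subsets of $A_x\cap W$ that are not edges inside $N(x)$. It starts at no less than $(\eps a^2-a)/2$ and has at most twice that rate. All relative decrements are $O(k/(\eps t))$, so Fact \ref{track} gives (\ref{inherit}).

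First delete uniformly random vertices from $V(F')$ until a {\em reserve} $Z$ of $\lceil zN'/a\rceil$ vertices remains. We may assume that $Z$ satisfies (\ref{inherit}). Put $m=|Z|-k''kt$, and fix $m$ disjoint $(k''-1)$-sets in $V(F')\setminus Z$, called {\em sockets}.

An {\em absorber} for a set $\{w_1,\ldots,w_{k''}\}$ consists of a good set $\{u_1,\ldots,u_{k''}\}$ and good $(k''-1)$-sets $T_1,\ldots,T_{k''}$, all disjoint, such that $T_j$ contains no neighbor of $u_j$ or $w_j$. It can be split into the classes $T_j\cup\{u_j\}$. Together with the $w_j$, it can be split into the classes $T_j\cup\{w_j\}$ and $\{u_1,\ldots,u_{k''}\}$.

Choose an absorber for each union of a socket with one vertex of $Z$. We keep the absorbers disjoint from each other, from $Z$ and from the sockets, which takes at most $\theta a$ vertices in all. Each $T_j$ is to be found among at least $N'-2(a+1)-\theta a$ vertices. If $k''\geq3$, Lemma \ref{pick} applies because $N'\geq k''q'$. If $k''=2$, this number is positive because $N'\geq(2+\lambda/2)a$. Set aside colors of size $k''$ as follows: $k''$ for each absorber, one for each socket, and $kt$ {\em spare} ones.

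Let $W_0$ be the rest of $V(F')$. Its size is the sum of the sizes of the common colors not set aside. Repeatedly delete from it a random class given by Lemma \ref{frac}, with $k'$ in place of $k$, and with the current proportion $\lambda_i$ of size $k'$ among the $q_i$ remaining colors. The number of remaining colors of size $k'$ has rate $1/q_i$, so whp $\lambda_i=(1\pm\theta)\lambda$ by Fact \ref{track}. Hence $q_i\geq(1-2\zeta)(\lceil(1+\theta)d\rceil+1)$. Together with (\ref{inherit}), this shows that Lemma \ref{frac}, with $\eps/2$, applies until $t$ colors remain.

At most $kt$ vertices of $W_0$ are left. Give each its own spare color, and complete its class by a good set of its non-neighbors in $Z$. Fill the other spare colors and the last $t$ colors with good subsets of $Z$. Lemma \ref{pick} in $F[Z]$ allows this, because $t$ is much smaller than $z$. By counting, exactly $k''kt$ vertices of $Z$ are used, so $m$ remain. Assign these to the $m$ sockets and use the corresponding absorbers. Split the other absorbers on their own. Every class is independent and is good after the removal of at most one vertex, so (a) holds.
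\end{proof}

\subsection{From a plan to a packing}

Apply Lemma \ref{rows} to $G_1$ with $\eps_1$ and to $G_2$ with $\eps_2$, where $\eps_2\leq L^{-10}$ and $\eps_1\leq\eps_2^2$. The rows of $G_2$ are called {\em columns}. Let there be $r$ rows and $q$ columns, and let the guest graphs $F_1,F_2$ have $N_1,N_2$ vertices. A {\em cell} $(R,C)$ consists of a row and a column.

For a row $R$, put $\ell_R(x)=d(x,R)/(\eps_1a)$ if $x\notin R$ and $d(x,R)\leq\eps_1a$, and put $\ell_R(x)=0$ otherwise. Let $\mathcal W_1$ consist of the weights $\ell_R$ and the indicators of neighborhoods in $G_1$. All have total at most $a$. Define $\ell_C$ and $\mathcal W_2$ in the same way for $G_2$. A proper coloring of an induced subgraph of $F_i$ is {\em fair} if $g(\hat I)\leq4L^3$ for every class $I$ and every $g\in\mathcal W_i$. By Lemma \ref{guest} we can apply Lemma \ref{color} to these graphs. We always include the weights $x\mapsto g(\hat x)/2$, so that the resulting coloring is fair.

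\begin{definition}
A {\em plan} consists of a partial packing $f_0$ of a set $J$ of guests of $G_1$ onto guests of $G_2$ that are heavy for no column, a fair coloring $\phi$ of $F_1-J$ by columns, a fair coloring $\psi$ of $F_2-f_0(J)$ by rows, and a set $P$ of cells. A cell $(R,C)$ is {\em blue} if some guest in $\phi^{-1}(C)$ is heavy for $R$. It is {\em red} if some guest in $\psi^{-1}(R)$ is heavy for $C$. We require:
\begin{enumerate}
\item[(P1)] each row $R$ is in $|R|-|\psi^{-1}(R)|$ cells of $P$, and each column $C$ is in $|C|-|\phi^{-1}(C)|$;
\item[(P2)] no cell is both blue and red;
\item[(P3)] $\sum_{x\in J\cap N(y)}d(f_0(x),C)\leq b/100$ for every $y\in X$ and every column $C$;
\item[(P4)] $\sum_{x\in J:\,f_0(x)\in N(v)}d(x,R)\leq a/100$ whenever $\psi(w)=R$ and $v\in\hat w$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{plan}
If there is a plan, then $G_1$ and $G_2$ pack.
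\end{lemma}
\begin{proof}
The {\em slots} of a row $R$ are its cells in $P$ and the guests in $\psi^{-1}(R)$. By (P1) there are $|R|$ of them. Some slots have a fixed position. A guest slot $w$ has position $w$. If $w$ is an extra of $C$ and $(R,C)\in P$, then this cell has the partner of $w$ as its position. The fixed positions of a row are pairwise non-adjacent, since $\psi$ is proper.

A cell is {\em associated} with its column, and a guest slot is associated with the columns for which it is heavy. So a slot is associated with at most $1/\eps_2$ columns. In each row, at most one cell and at most one guest slot are associated with a given column.

\medskip\noindent{\bf First round.} We match each row to its slots. If $x$ is an extra of $R$ and $(R,\phi(x))\in P$, we give this cell to the partner of $x$ in advance. The cell is blue, so by (P2) it has no fixed position.

Let $I_C$ consist of $\phi^{-1}(C)$ and the vertices that have so far received a slot associated with $C$. At the start $I_C$ is independent in $G_1$. A vertex is {\em placed} if it lies in $J$ or has received a slot with a fixed position. We treat the rows in turn. A vertex $y\in R$ may take a slot unless
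\begin{itemize}
\item $y$ has a neighbor in $I_C\setminus R$ for a column $C$ associated with the slot, or
\item the slot has a fixed position $v$, and $(y,v)$ conflicts with the pair of a placed vertex.
\end{itemize}
If $m\geq0.99a$ vertices of $R$ are to be matched, mark each of the $m^2$ assignments with probability $L^2/m$. We use only marked assignments.

Let $g\in\mathcal W_1$. Let $h$ be either the indicator of the slots associated with one column, or a weight of $\mathcal W_2$ evaluated at the fixed positions (and zero at the other slots). Since $\psi$ is fair, $h$ has total at most $4L^3$ on the slots of each row. By Fact \ref{freed}, whp for all such $g$ and $h$,
\begin{equation}\label{marks}
\sum_{(y,s)\ \mathrm{marked}}g(y)h(s)\leq L^6.
\end{equation}

A vertex of $R$ has at most $\eps_1a$ neighbors outside $R$. Each of them rules out at most $2/\eps_2+4L^3$ slots. So the vertex may take at least $0.9m$ slots.

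Now fix a slot of $R$ that was not given in advance. Suppose that a guest heavy for $R$ lies in $I_C$ for an associated column $C$. By (P2) the slot is the cell $(R,C)$. The guest is unique and is not an extra of $R$, so it rules out at most $2a/3$ vertices. By fairness, (P4) and (\ref{marks}) with $g=\ell_R$, all other causes together rule out at most
$$(4L^3+L^6)\eps_1a/\eps_2+a/100+L^6\eps_1a\leq a/50$$
vertices. Hence Lemma \ref{hall} applies, and whp every row is matched. The placed vertices form a partial packing, and every edge inside a set $I_C$ joins two vertices of one row.

\medskip\noindent{\bf Second round.} Let $Y_C$ consist of $\phi^{-1}(C)$ and the vertices in those cells of $C$ that have no fixed position. The sets $Y_C$ partition the unplaced vertices. Each $Y_C$ is independent, and by (P1) its size $m\geq0.99b$ is the number of unused positions in $C$. By fairness and (\ref{marks}), every vertex has at most $2L^6$ neighbors in $Y_C$.

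We match $Y_C$ to the unused positions of $C$, column by column, avoiding conflicts with all earlier pairs. Again we use only assignments marked with probability $L^2/m$. By Fact \ref{freed}, whp for every $y$ and $C$ the sum of $\ell_C(v)$ over all marked $(z,v)$ with $z\in N(y)$ is at most $L^9$.

Let $y\in Y_C$, and let $z$ be a neighbor of $y$ whose position lies in $C$ or is a guest heavy for $C$. Then $z\in I_C$, so $y$ and $z$ lie in one row $R$. Thus $y$ holds the cell $(R,C)$, and $z$ holds the guest slot associated with $C$. This guest is not an extra of $C$, because the cell has no fixed position. So there is at most one such $z$; its position is outside $C$, and it rules out at most $2b/3$ positions. By (P3), (\ref{marks}) and the previous paragraph, the other neighbors of $y$ rule out at most $b/100+(L^6+L^9)\eps_2b\leq b/50$ positions.

It also follows that a position $v\in C$ can lose a vertex of $Y_C$ only through one of its at most $\eps_2b$ neighbors outside $C$. So it loses at most $2L^6\eps_2b\leq m/10$ vertices. Lemma \ref{hall} applies again, and whp we obtain a packing.
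\end{proof}

We now construct plans. Increasing $b$ as far as (\ref{bec}) allows, we assume from now on that $n\leq(a+2)(b+2)$. The parameters are chosen below, and $1/a$ and $1/b$ are $\ll$ all of them.

\subsection{Both graphs are extremal}\label{both}

Let $\eps_2=L^{-10}$, $\eps_1=\eps_2^2$ and $\alpha\ll\theta\ll1/K\ll\eps_1$. Suppose that $\bs_1,\bs_2\leq\alpha$. We find a plan with $J=\emptyset$, so only (P1) and (P2) matter.

By (R4), each of $N_1$, $N_2$, $\sum s_R$ and $\sum s_C$ is at most $\sqrt\alpha\,n$. Call a row {\em typical} if $s_R\leq\theta a$, and a column typical if $s_C\leq\theta b$. Then $q\leq(1+\theta)a$, at most $\theta a$ columns are atypical, and the typical columns contain at least $(1-\theta/2)n$ positions. Let $\beta_1$ be $N_1$ divided by the number of these positions, and put $\kappa_1=\beta_1(b+1)$. Then $\kappa_1\leq(1+\theta)N_1/a\leq2\sqrt\alpha\,b$. Define $\beta_2$ and $\kappa_2$ symmetrically.

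\medskip\noindent{\bf Choosing the sizes.} Consider the following network. Each row $R$ supplies $|R|$ units and a node $F_1$ supplies $N_1$. Each column $C$ demands $|C|$ units and a node $F_2$ demands $N_2$. There is an arc of capacity $1$ from each row to each column. From $F_1$ there is an arc of capacity $\lfloor\kappa_1\rfloor$ to each typical column. There is also an arc of capacity $\lceil(\kappa_1-\lfloor\kappa_1\rfloor)q\rceil$ from $F_1$ to an auxiliary node, which has an arc of capacity $1$ to each typical column. The typical rows are joined to $F_2$ symmetrically.

Send $\beta_1|C|$ from $F_1$ to each typical column, and $\beta_2|R|$ from each typical row to $F_2$. The remaining supplies $r'_R$ sum to $m=n-N_1-N_2$, and so do the remaining demands $c'_C$. We have $N_1/(n-N_2)\leq\beta_1\leq\theta/2$. So every column, typical or not, has
$$c'_C\leq(b+1)(1-\beta_1)\leq(b+1)m/(n-N_2),$$
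and similarly $r'_R\leq(a+1)m/(n-N_1)$. Send $r'_Rc'_C/m$ from $R$ to $C$. By (\ref{bec}) this is at most
$$\frac{(n+1)m}{(n-N_1)(n-N_2)}\leq\frac{n+1}n.$$
Scaling everything by $n/(n+1)$ gives a feasible flow of value more than $n-1$. The capacities are integers, so there is an integral flow of value $n$.

Let $P$ be the set of cells that this flow uses. Let $k_C$ be the amount that $C$ receives from $F_1$, and let $k_R$ be the amount that $R$ sends to $F_2$. Any colorings with these class sizes satisfy (P1). What we say next about $F_1$ holds symmetrically for $F_2$.

If all $r$ cells of a column $C$ are in $P$, then $r+k_C\leq b+1$. Since $n\leq r(a+1)+N_1$, (\ref{bec}) then gives
\begin{equation}\label{full}
N_1\geq k_C(a+1)-1.
\end{equation}
So if $k_C\geq1$ and (\ref{full}) fails, there is a cell $(R,C)\notin P$. At least $0.98a$ typical columns $C'$ have $(R,C')\in P$. For any of them we may {\em shift} a unit from $C$ to $C'$: we replace $(R,C')$ by $(R,C)$ in $P$, decrease $k_C$ by $1$, and increase $k_{C'}$ by $1$. This preserves the counts in (P1) and changes no $k_R$.

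Call $F_1$ {\em tiny} if $N_1<a/2$. Then every unit can be shifted. Shifting each unit once, we can give the guests distinct columns one at a time, with at least $0.4a$ choices for each. Such a coloring is fair.

Suppose that $F_1$ is not tiny, and let $k=\max k_C$. If $k=\lfloor\kappa_1\rfloor+1$, then at most $(\kappa_1-k+1)q+1$ columns have $k_C=k$. If $k\leq\kappa_1$, then $N_1-(k-1)a\geq a-\theta N_1$. Either way (\ref{even}) holds with $4\theta$. It may happen that $N_1\leq2a$ and all $k_C\in\{0,2\}$. Then (\ref{even}) gives $N_1\geq2a-8\theta N_1$, and (\ref{full}) fails for $k_C=2$. We make one shift. It creates an odd size, and (\ref{even}) still holds with $9\theta$. (This is the step that fails for Construction \ref{constr}.) Thus Lemma \ref{color} applies to $F_1$, with the typical columns as colors and $\sqrt\theta$ in place of $\theta$.

\medskip\noindent{\bf Choosing the colorings.} Suppose that one of the guest graphs is tiny, say $F_1$; the other case is symmetric. Color $F_2$ first, by Lemma \ref{color} or by shifts. Each row has at most $(\kappa_2+2)/\eps_2$ red cells. So (P2) excludes at most $(\kappa_2+2)/(\eps_1\eps_2)\leq\theta a$ columns for a guest of $G_1$, and we can color $F_1$ by shifts.

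Suppose that neither is tiny. For a typical column $C$, let $h_C\leq6\theta b/\eps_2$ be the number of guests heavy for $C$. Note that $\sum h_C\leq N_2/\eps_2$. For a typical row $R$, let $g_R$ be the indicator of the at most $6\theta a/\eps_1$ guests heavy for $R$. Color $F_1$ by Lemma \ref{color}, using (b) for the weights $g_R$ and $h(C)=\eps_2h_C/(6\theta b)$. Forbid $R$ for a guest $w$ of $G_2$ if $w$ is heavy for a column $C$ such that $(R,C)$ is blue. A typical row is forbidden for at most
$$\sum_xg_R(x)h_{\phi(x)}\leq K\Big(\frac{6\theta N_2}{\eps_1\eps_2}+\frac{6\theta b}{\eps_2}\Big)\leq\sqrt\theta\,N_2$$
guests. A guest has at most $(\kappa_1+2)/(\eps_1\eps_2)\leq\theta b$ forbidden rows. So Lemma \ref{color} gives a coloring $\psi$ of $F_2$ that satisfies (P2), and we have a plan.

\subsection{Only one graph is extremal}\label{one}

Keep $\alpha$ from Section \ref{both}, and choose new parameters $\alpha'\ll\eps_1\ll\eps_2\ll\alpha$. Suppose that $\bs_1\leq\alpha'$ and $\bs_2>\alpha$. By (R4) we have $N_1\leq\sqrt{\alpha'}\,n$ and $r=(1\pm\eps_1)b$. Let $S$ be the set of guests of $G_2$ that are heavy for no column. Then $|S|\geq N_2-\eps_2n$, and by (R4) the sparsities in $S$ sum to at least $\alpha n/2$. In particular $|S|\geq\alpha n/2$ and $q\leq a$.

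\medskip\noindent{\bf The coloring $\phi$.} Take a fair coloring of $F_1$ with $a+1$ classes whose sizes differ by at most one. This is trivial if $N_1<a/2$, and is given by Lemma \ref{color} otherwise. By (\ref{bec}),
$$N_1\geq n-r(a+1)\geq(b+1-r)(a+1)-1.$$
So there are $a$ classes of size at least $b+1-r$. Assign $q$ of them, chosen uniformly at random, to the columns. This defines $\phi$. Let $J$ be the union of all the other classes.

A vertex has at most $4L^3$ neighbors in each class. By Hoeffding's inequality for sampling without replacement, we may assume that $G_1[J]$ has maximum degree at most $a'=a-q+\lceil\eps_2a\rceil$. Since $q(b+1)\geq n-N_2$, we have $a'b\leq N_2+2\eps_2n\leq(1+\sqrt{\eps_2})|S|$.

\medskip\noindent{\bf The partial packing $f_0$.} Add isolated vertices to $G_1[J]$ until it has $|S|$ vertices. Its average sparsity is then at least $1/2$, and that of $G_2[S]$ is at least $\alpha/2$. Pack these two graphs by Theorem \ref{nonextThm}, with degree bounds $a',b$ and with $\xi=\sqrt{\eps_2}$. Let $f_0$ be the restriction of the packing to $J$.

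We use the tests $(\mathbf 1_{J\cap N(y)},\ell_C)$ and $(\mathbf 1_J,\mathbf 1_{N(v)})$ for all $y$, $C$ and $v$, restricted to these graphs and padded where necessary. The first kind bounds the sum in (P3) by $(2L/\alpha+L^3)\eps_2b\leq b/100$. The second kind shows that every position has at most $\eps_1b$ neighbors in $f_0(J)$.

\medskip\noindent{\bf The cells and the coloring $\psi$.} A column $C$ needs $|C|-|\phi^{-1}(C)|$ cells, and this number lies between $0$ and $r$. Serve the columns in turn, running through the rows cyclically, and let $P$ be the resulting set of cells. The numbers of cells in the rows differ by at most one.

Now (P1) prescribes the class sizes of $\psi$. They sum to $N=N_2-|J|\geq\alpha n/4$ and differ by at most $\eps_1a$. So they are positive, and their maximum $k$ satisfies $kb\leq(1+\sqrt{\eps_1})N$. Hence (\ref{even}) holds with $b$ in place of $a$ and with $\theta=\eps_1^{1/3}$. Also $N>2b$.

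Forbid a row $R$ for a guest $w$ if $\psi(w)=R$ would violate (P2) or (P4). For a given guest, (P2) forbids at most $(N_1/a+1)/(\eps_1\eps_2)\leq\eps_1b$ rows. Since $\hat w$ has at most $2\eps_1b$ neighbors in $f_0(J)$, (P4) forbids at most $200\eps_1b$ rows. A given row has at most $6\eps_1^3a$ blue cells, so (P2) forbids it for at most $6\eps_1^3ab$ guests. Summing the left side of (P4) over all $v$ gives at most $6as_Rb$, so (P4) forbids it for at most $600s_Rb$ guests. Thus each guest has at most $\theta b$ forbidden rows, and each row is forbidden for at most $\theta N$ guests. Lemma \ref{color}, applied to $F_2-f_0(J)$, gives $\psi$ and completes the plan.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\alpha$ and $\alpha'$ be as in Sections \ref{both} and \ref{one}. All our parameters are fixed powers of $1/L$, so every requirement on $a$ and $b$ holds when $c$ is large enough. If $\bs_1,\bs_2>\alpha'$, then $G_1$ and $G_2$ pack by Theorem \ref{nonextThm} with $\eps=\alpha'^2$. Otherwise we may assume by symmetry that $\bs_1\leq\alpha'$. Section \ref{both} gives a plan if $\bs_2\leq\alpha$, and Section \ref{one} gives a plan if $\bs_2>\alpha$. By Lemma \ref{plan} the graphs pack.
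\end{proof}

\end{document}
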